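\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\k{\Bbbk}
\def\F{\mathcal F}
\def\B{\mathcal B}
\def\J{\mathcal J}
\def\g{\mathfrak g}
\def\bi{{\mathbf i}}
\def\bj{{\mathbf j}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\eps{\varepsilon}
\def\ch{\operatorname{ch}}
\def\len{\operatorname{len}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}

\title{Equating spin decomposition numbers for different primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C30, 20C25, 20C20, 20C08, 17B67}

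\begin{document}
\begin{abstract}
We prove that when $p$ is large compared with $w$ the spin $p$--blocks of
weight $w$ of the symmetric groups have the same decomposition matrices as
Hecke--Clifford superalgebras at complex roots of unity. We also prove that,
for all odd $p$, the decomposition numbers and Cartan invariants of these
blocks are bounded in terms of $w$ alone. Both results come from a runner
removal theorem for quiver Hecke superalgebras which holds in every
characteristic other than two.
\end{abstract}

\maketitle

\section{Introduction}
Our conventions for the spin representations of the symmetric groups are those
of \cite{Kl}. In particular, $p$ is an odd prime and, unless we say otherwise,
decomposition numbers are multiplicities of simple supermodules.

Here are the non--zero entries in the column of the basic spin module in two
spin decomposition matrices.
$$\begin{array}{l|l}
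22&2\\ 21,1&1\\ 12,10&2\\ 11,10,1&2\\
\multicolumn2c{n=22\text{ and }p=11}
\end{array}
\qquad\qquad
\begin{array}{l|l}
26&2\\ 25,1&1\\ 14,12&2\\ 13,12,1&2\\
\multicolumn2c{n=26\text{ and }p=13}
\end{array}$$
Both blocks have weight $2$, and the partitions on the right come from those on
the left by inserting two empty runners into an abacus.

Similar coincidences for the symmetric groups themselves led James and
Mathas~\cite{JM} to their runner removal theorem. That theorem concerns Hecke
algebras and $q$--Schur algebras over $\C$. Chuang and Miyachi~\cite{CM} lifted
it to a Morita equivalence. Fayers~\cite{Fa1} generalized it and deduced that
finding all of the characteristic zero decomposition numbers of a given weight
is a finite problem. To carry such statements over to a group in characteristic
$p$ one has to control the adjustment matrix. James~\cite{Ja} conjectured that
this matrix is the identity when $p$ exceeds the weight, but this is
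false~\cite{W2,Sp}.

Much less is known for the double covers. M\"uller~\cite{Mu} dealt with the
blocks of weight one, and Fayers, Kleshchev and Morotti~\cite{FKM} with the RoCK
blocks of abelian defect. Kessar~\cite{Ke} showed that there are only finitely
many decomposition matrices when both the prime and the weight are fixed.
Leclerc and Thibon~\cite{LT} introduced a canonical basis for comparison with the
spin decomposition numbers, and Fayers~\cite{Fa2} computed it in weight two.
However, there is no spin analogue of Ariki's theorem, so the method of
\cite{JM,Fa1} is not available even in characteristic zero.

In this paper we let the prime vary. Our main result is that the spin analogue of
James's conjecture holds in each weight $w$ for all primes $p>p_0(w)$. For a fixed
root of unity it is easy to see that only finitely many primes are exceptional.
This says nothing about the double covers, for which the order of the root of
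unity is $p$ itself. We need a bound which does not depend on that order. We
obtain one by showing that, in any characteristic other than two, every column of
a decomposition matrix of weight $w$ comes from an abacus with $O(w^{10})$
runners. We also prove a spin version of the James--Mathas theorem, and we show
that $p_0(w)$ cannot be a polynomial in $w$.

The proof uses the quiver Hecke superalgebras of Kang, Kashiwara and
Tsuchioka~\cite{KKT}. We first cut out the core by an idempotent, as is done for
RoCK blocks in \cite{CK,KL}. We then contract an edge of the Dynkin diagram,
starting from the subdivision homomorphism of Maksimau~\cite{Mak} and Riche and
Williamson~\cite{RW}. Qin~\cite{Qin} has related this homomorphism to runner
removal in type $A$. Subdivision by itself handles only runners which every bead
crosses in the same way, so we use its derived functor. The complexes which arise
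are like those in the categorified braid group action of~\cite{ALLR}. Finally, a
monotonicity argument on tableaux finds an edge which can be contracted.

\section{Abacuses and quiver Hecke superalgebras}
Fix $\ell\ge1$ and set $h=2\ell+1$ and $I=\{0,\dots,\ell\}$. We identify a strict
partition $\lambda$ with its set of parts, which we think of as beads on the
positive integers, and we write $\len\lambda$ for the number of parts. The
positions congruent to $a$ modulo $h$ form {\sf runner} $a$.

A node in column $c$ of the unshifted diagram of $\lambda$ has {\sf residue}
$i\in I$ if $c\equiv i+1$ or $c\equiv-i\pmod h$. Adding such a node moves a bead
from position $c-1$ to the empty position $c$, or creates a bead if $c=1$. A
{\sf tableau} of shape $\lambda/\nu$ is a sequence of such moves leading from
$\nu$ to $\lambda$, and its {\sf word} is its sequence of residues. Let
$\ch(\lambda/\nu)$ be the function on words which counts the tableaux of this
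shape, and put $\ch\lambda=\ch(\lambda/\varnothing)$. The words in the support of
$\ch(\lambda/\nu)$ are the {\sf words of} $\lambda/\nu$.

Let $z>-h$ be an integer. If $z\ge0$ then {\sf adding a bar at $z$} means moving a
bead from $z$ to $z+h$, or creating one at $h$ if $z=0$. If $z<0$ it means creating
beads at $-z$ and $z+h$. The new positions must be empty beforehand. Every strict
partition is obtained from a unique {\sf bar core} $\kappa$ by adding some number
$w$ of bars. The partitions with core $\kappa$ and {\sf weight} $w$ form the block
$\B(\kappa,w)$. The bar cores correspond to the sequences
$(q_1,\dots,q_\ell)\in\Z^\ell$: runner $0$ is empty and the beads on runners
$\pm a$ are at
\begin{equation}\label{core}
|a+\rho h|,\qquad\text{where }0\le\rho<q_a\text{ or }q_a\le\rho<0.
\end{equation}

Now suppose that $3\le a\le\ell-2$ and fix an integer $q_a$. Let $\nu$ be a strict
partition, drawn on $h-2$ runners. Relabel its parts using the increasing
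bijection from the positive integers to the positive integers which are not
congruent to $\pm a$ modulo $h$. Then add the beads (\ref{core}), and call the
result $\nu^+$. Each bar core $\kappa$ for $h$ with this value of $q_a$ is equal to
$(\kappa^-)^+$ for a unique bar core $\kappa^-$ for $h-2$. The map
$\nu\mapsto\nu^+$ embeds $\B(\kappa^-,w)$ in $\B(\kappa,w)$.

\begin{Example}
Take $h=13$, $a=3$ and $q_a=0$. Then $(21,1)^+=(25,1)$ and $(12,10)^+=(14,12)$, as
in the introduction. If instead $q_a=-2$ then $(12,10)^+=(23,14,12,10)$.
\end{Example}

Let $\g$ be the Kac--Moody algebra of type $A^{(2)}_{2\ell}$, with Cartan matrix
$(a_{ij})$, simple roots $\alpha_i$ and null root
$\delta=2\alpha_0+\dots+2\alpha_{\ell-1}+\alpha_\ell$. The {\sf Fock space} $\F$ is
the complex vector space with the strict partitions as a basis. It is a
$\g$--module in which $f_i\lambda$ is the sum of the strict partitions obtained by
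adding a node of residue $i$ to $\lambda$. The empty partition generates the basic
module $V=V(\Lambda_0)$; see \cite{LT}. The blocks span the weight spaces of $\F$,
and the bar cores are extremal vectors of $V$. Each bar has content $\delta$. Let
$V(\kappa,w)$ be the intersection of $V$ with the span of $\B(\kappa,w)$. For a
word $\bi=(i_1,\dots,i_n)$ put $f_\bi=f_{i_n}\dots f_{i_1}$.

Let $\k$ be a field of characteristic different from two. Set $Q_{ii}=0$ and
$Q_{ij}=1$ if $|i-j|>1$, and let
$Q_{i,i+1}(u,v)=Q_{i+1,i}(v,u)=u^{-a_{i,i+1}}-v$. Thus $Q_{i,i+1}(u,v)=u-v$ for
$1\le i\le\ell-2$. If $\beta$ is a sum of $n$ simple roots then the {\sf quiver
Hecke superalgebra} $R_\beta$ is generated by $y_1,\dots,y_n$,
$\psi_1,\dots,\psi_{n-1}$ and orthogonal idempotents $e(\bi)$ with sum $1$, one for
each word of content $\beta$. The odd generators are the $y_re(\bi)$ with $i_r=0$
and the $\psi_re(\bi)$ with $i_r=i_{r+1}=0$. Generators on disjoint strands
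supercommute, $y_re(\bi)=e(\bi)y_r$, $\psi_re(\bi)=e(s_r\bi)\psi_r$ and
\begin{gather*}
(\psi_ry_{r+1}-y_r\psi_r)e(\bi)=(y_{r+1}\psi_r-\psi_ry_r)e(\bi)
   =\delta_{i_ri_{r+1}}e(\bi),\\
\psi_r^2e(\bi)=Q_{i_ri_{r+1}}(y_r,y_{r+1})e(\bi),\\
(\psi_{r+1}\psi_r\psi_{r+1}-\psi_r\psi_{r+1}\psi_r)e(\bi)
 =\delta_{i_ri_{r+2}}
 \tfrac{Q_{i_ri_{r+1}}(y_{r+2},y_{r+1})-Q_{i_ri_{r+1}}(y_r,y_{r+1})}
       {y_{r+2}-y_r}e(\bi).
\end{gather*}
The first and last lines are modified when the Kronecker delta compares two
letters $0$; see \cite[\S3]{KKT}. The form of this modification will not matter to
us. The algebra is defined over $\Z$ and has a basis
$\{\psi_\sigma y_1^{c_1}\dots y_n^{c_n}e(\bi)\}$, where $\psi_\sigma$ is formed from
any one reduced expression for the permutation $\sigma$. Changing the reduced
expression changes $\psi_\sigma e(\bi)$ only by a sign and by terms with fewer
$\psi$'s. The cyclotomic quotient $R^{\Lambda_0}_\beta$ is obtained by setting
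$y_1^{\delta_{i_10}}e(\bi)=0$.

By a {\sf module} we mean a finite dimensional module, without any grading, on
which the $y_r$ are nilpotent. Its character is the function
$\ch M(\bi)=\dim e(\bi)M$, and $\bi$ is a {\sf word of} $M$ if $e(\bi)M\ne0$. We
need three results of Kang, Kashiwara and Oh~\cite{KKO}; see also \cite{KL}.
\begin{itemize}
\item[(A)] The simple $R_\beta$--modules are absolutely simple and their characters
are linearly independent.
\item[(B)] Suppose that $M$ is simple and that $b$ is maximal such that some word
of $M$ begins with $i^b$. Then there is a simple $R_{\beta-b\alpha_i}$--module $M'$
such that $\ch M(i^b\bj)=b!\ch M'(\bj)$ for all $\bj$. Moreover, $M'$ determines $M$.
\item[(C)] The characters of the simple $R^{\Lambda_0}_\beta$--modules are a basis
of the space of functions $\bi\mapsto\xi(f_\bi\varnothing)$, where $\xi$ is a linear
form on $V_{\Lambda_0-\beta}$.
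\end{itemize}

Let $\beta$ be the content of the partitions in $\B(\kappa,w)$. We call the simple
$R^{\Lambda_0}_\beta$--modules the {\sf simple modules in the block} $(\kappa,w)$.
When $w=0$ there is only one, and its character is $z_\kappa\ch\kappa$ for some
$z_\kappa>0$. By (C) we can define the {\sf reduced decomposition numbers}
$d_{\lambda M}$ and the {\sf columns} $P_M$ by
$$z_\kappa\ch\lambda=\sum_M d_{\lambda M}\ch M\qquad\text{and}\qquad
  P_M=\sum_{\lambda\in\B(\kappa,w)}d_{\lambda M}\lambda.$$
Equivalently, $z_\kappa f_\bi\varnothing=\sum_M\ch M(\bi)P_M$. Hence the $P_M$ are a
basis of $V(\kappa,w)$, and this basis and the set of simple characters determine
each other.

These numbers have the following meaning. Take either the Sergeev superalgebra of
degree $n$ over an algebraically closed field of characteristic $h$, or the
Hecke--Clifford superalgebra over $\C$ at a primitive $h^{\text{th}}$ root of unity.
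By \cite{KKT} its simple supermodules $X_M$ correspond to the simple modules $M$
over the same field. The formal character of $X_M$ is
$2^{n-\lfloor n_0/2\rfloor}\ch M$, where $n_0$ is the number of letters $0$. The
reduction $\bar S(\lambda)$ of the ordinary, or generic, simple supermodule has
formal character $2^{n-\lfloor\len\lambda/2\rfloor}\ch\lambda$; see
\cite{JN,BK,Kl}. As $\bar S(\kappa)$ is simple, it follows that
\begin{equation}\label{convert}
[\bar S(\lambda):X_M]
 =2^{\,w+\lfloor\len\kappa/2\rfloor-\lfloor\len\lambda/2\rfloor}\,d_{\lambda M}.
\end{equation}
The power of two lies between $1$ and $2^w$. The Sergeev superalgebra is the tensor
product of the twisted group algebra of the symmetric group with a Clifford
algebra. So when $h=p$ the numbers (\ref{convert}) are the spin decomposition
numbers, up to the usual factors $2^{\pm1}$ when $n$ is odd \cite{Kl}. We use the
Sergeev normalization throughout.

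By (\ref{convert}) we have $d_{\lambda M}\ge0$ in characteristic zero. Every module
over $\Q$ contains a stable lattice, so it can be reduced modulo $p$. Therefore
\begin{equation}\label{positive}
d_{\lambda M}\ge0\quad\text{for every $\ell$ and every $\k$.}
\end{equation}

We can now state our results. From here on $w\ge1$.

\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. Suppose that
$p>p_0(w)=\exp(\exp(Cw^{12}))$. Then, for every $\ell$, every simple module over
$\Q$ in a block of weight $w$ remains simple modulo $p$. In particular, every spin
$p$--block of weight $w$ has the same decomposition matrix as the corresponding
block of the Hecke--Clifford superalgebra at a primitive complex $p^{\text{th}}$
root of unity.
\end{Theorem}

We deduce this from the next theorem, in which there is no restriction on $\k$.
Extend the map $\nu\mapsto\nu^+$ linearly.

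\begin{Theorem}\label{removal}
Suppose that $\ell>\ell_0(w)=2\cdot10^6w^{10}$ and let $M$ be a simple module in the
block $(\kappa,w)$. Then there exist $a$, with $3\le a\le\ell-2$, and a simple module
$M^-$ in the corresponding block $(\kappa^-,w)$ such that $P_M=(P_{M^-})^+$.
\end{Theorem}

\begin{Corollary}\label{bounded}
The decomposition numbers and Cartan invariants of a spin block of weight $w$ of a
double cover of a symmetric group are bounded by a function of $w$ which does not
depend on the odd prime $p$. So is the number of ordinary constituents of a
projective indecomposable module. This holds for modules as well as for
supermodules.
\end{Corollary}

In Theorem~\ref{removal} the runners which are removed depend upon $M$. If the new
runners hold enough beads then all of the columns can be treated at once. This is
the analogue of the theorem of James and Mathas.

\begin{Theorem}\label{remote}
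Suppose that $3\le a\le\ell-2$ and $q_a\le-(|\kappa^-|+wh)$. Then for each simple
module $M^-$ in the block $(\kappa^-,w)$ there is a simple module $M$ in the block
$(\kappa,w)$ such that $P_M=(P_{M^-})^+$.
\end{Theorem}

\begin{Corollary}\label{primes}
Suppose that $p'>p>p_0(w)$ are primes. Then the decomposition matrix of any spin
$p$--block of weight $w$ is a submatrix of the decomposition matrix of a spin
$p'$--block of weight $w$.
\end{Corollary}

\section{Words and skew tableaux}
Our first step is to replace a block, whose core can be arbitrarily large, by a
set of $R_{w\delta}$--modules.

Let $\theta$ be the content of $\kappa$. Write
$\Lambda_0-\theta=s_{i_k}\dots s_{i_1}\Lambda_0$, where the $t^{\text{th}}$ reflection
subtracts $b_t\alpha_{i_t}$ and $b_t>0$. Put $\bi_\kappa=i_1^{b_1}\dots i_k^{b_k}$ and
$b_\kappa=b_1!\dots b_k!$. Then $f_{\bi_\kappa}\varnothing$ is a non--zero multiple
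of $\kappa$.

\begin{Lemma}\label{truncate}
For each simple $R^{\Lambda_0}_{\theta+\beta}$--module $M$ there is an
$R_\beta$--module $\dot M$, which is simple or zero, such that
$\ch M(\bi_\kappa\bj)=b_\kappa\ch\dot M(\bj)$ for all $\bj$. The characters of the
non--zero $\dot M$ are a basis of the space of functions $\bj\mapsto\xi(f_\bj\kappa)$,
where $\xi$ is a linear form on $V$.
\end{Lemma}

\begin{proof}
The weight $s_{i_t}\dots s_{i_1}\Lambda_0-\alpha_{i_t}$ does not occur in $V$. So, by
(C), no word of $M$ begins with $i_1^{b_1}\dots i_{t-1}^{b_{t-1}}i_t^{b_t+1}$. If some
word of $M$ begins with $\bi_\kappa$ we can therefore apply (B) $k$ times. This gives
a simple module $\dot M$ which determines $M$. The last statement follows from (A)
and (C).
\end{proof}

Taking $\beta=0$ shows that $z_\kappa f_{\bi_\kappa}\varnothing=b_\kappa\kappa$. Hence,
for every word $\bj$ of content $w\delta$,
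\begin{equation}\label{expand}
f_\bj\kappa=\sum_M\ch\dot M(\bj)P_M,\qquad\text{that is,}\qquad
\ch(\lambda/\kappa)=\sum_Md_{\lambda M}\ch\dot M.
\end{equation}
Since $P_M\ne0$, this and (\ref{positive}) give the following.

\begin{Corollary}\label{oneshape}
For each simple module $M$ in the block $(\kappa,w)$ there is a partition
$\lambda\in\B(\kappa,w)$ such that every word of $\dot M$ is a word of
$\lambda/\kappa$.
\end{Corollary}

Call a word {\sf thin} if its letters are distinct and form an interval in $I$. The
empty word is thin.

\begin{Lemma}\label{thin}
The vectors $f_\bj\kappa$, for $\bj$ of content $w\delta$, span $V(\kappa,w)$. If
$\ell\ge3$ then it is enough to use the concatenations of $4w$ thin words.
Consequently, if $M$ is a simple module in the block $(\kappa,w)$ then $\dot M\ne0$,
and if $\ell\ge3$ then $\dot M$ has a word which is such a concatenation.
\end{Lemma}

\begin{proof}
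The imaginary root spaces and the centre of $\g$ span a Heisenberg algebra. The
centre acts non--trivially on $V$ and $\g_{n\delta}\kappa=0$ for $n>0$. So the
symmetric algebra on $\bigoplus_{n>0}\g_{-n\delta}$ acts freely on $\kappa$. By
\cite[Prop.~12.13]{Kac} and Weyl group invariance,
$$\sum_{w\ge0}\dim V(\kappa,w)x^w=\prod_{n\ge1}(1-x^n)^{-\dim\g_{n\delta}}.$$
Therefore $V(\kappa,w)$ is the sum of the spaces
$\g_{-n_1\delta}\dots\g_{-n_t\delta}\kappa$ with $n_1+\dots+n_t=w$.

Suppose that $\ell\ge3$, and let $\mathfrak l\cong\mathfrak{sl}_\ell$ be the
subalgebra for the vertices $1,\dots,\ell-1$. Under the adjoint action of
$\mathfrak l$ the elements $f_0$ and $f_\ell$ generate irreducible modules $U_0$ and
$U_\ell$, with highest weights $\omega_1$ and $2\omega_{\ell-1}$. By the Jacobi
identity $\g_{-n\delta}$ is spanned by iterated brackets of $2n$ elements of $U_0$
and $n$ elements of $U_\ell$. The weights of $U_0$ are $-(\alpha_0+\dots+\alpha_i)$,
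so $U_0$ lies in the span of the $f_\bj$ with $\bj$ thin. The module $U_\ell$ is a
symmetric square. It is spanned by $f_\ell$, $[Y,f_\ell]$ and $[X,[Y,f_\ell]]$, where
$X$ and $Y$ are root vectors of weights $-(\alpha_i+\dots+\alpha_{\ell-1})$ for various
$i\ge1$. So two thin words suffice for $U_\ell$, and $4n$ suffice for $\g_{-n\delta}$.
The last claim follows from (\ref{expand}).
\end{proof}

We next look at the tableaux of shape $\lambda/\kappa$, for
$\lambda\in\B(\kappa,w)$. An {\sf edge} is an integer $a$ with $1\le a\le\ell$. It
joins the residues $a-1$ and $a$, which are the residues of the moves on to and off
the runners $\pm a$. The edge $a$ is {\sf passive} for $\lambda$ if $\lambda$ and
$\kappa$ agree on these runners; otherwise it is {\sf active}. There are at most $w$
active edges.

Suppose that $1\le i\le\ell-1$. An $i$--node in column $c$ has {\sf level}
$\rho\in\Z$ if $c-\frac12=|i+\frac12+\rho h|$. Number the $i$--nodes of
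$\lambda/\kappa$ from $1$ to $2w$ by decreasing level, and from top to bottom within
a column. For $2\le a\le\ell-1$ the {\sf type} $r_\lambda(a)$ of the edge $a$ is the
number of $(a-1)$--nodes of $\lambda/\kappa$ of level at least $q_a$. Finally, set
$g_a=a+q_ah$. These integers are distinct.

\begin{Lemma}\label{edges}
Suppose that $2\le a,b,c\le\ell-1$.
\begin{enumerate}
\item Let $a$ be passive. Then in any tableau of shape $\lambda/\kappa$ the
$k^{\text{th}}$ $(a-1)$--node is added before the $k^{\text{th}}$ $a$--node if and only
if $k\le r_\lambda(a)$.
\item If $g_b<g_a<g_c$ and $r_\lambda(b)=r_\lambda(c)$ then $a$ is passive and
$r_\lambda(a)=r_\lambda(b)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The nodes of level $\rho$ and residues $a-1$ and $a$ are the moves into and out of
the position $x=|a+\rho h|$. The move into $x$ has residue $a-1$ if $\rho\ge0$ and
residue $a$ if $\rho<0$. Entries and exits alternate, and they are equal in number
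because $a$ is passive. An entry comes first if and only if $x\notin\kappa$. By
(\ref{core}) this means that residue $a-1$ comes first if and only if $\rho\ge q_a$.
This proves (i).

For (ii), build $\lambda$ from $\kappa$ by adding $w$ bars. Let $Z$ be the multiset
which contains $z+h$ and $-z$ for each bar added at $z$. If $t\in\frac12+\Z$ then
$\lambda/\kappa$ has $\#\{\zeta\in Z\mid\zeta-h<t<\zeta\}$ nodes in column
$|t|+\frac12$. The interval $(\zeta-h,\zeta)$ contains exactly one number
$a-\frac12+\rho h$, and $\rho\ge q_a$ if and only if $\zeta\ge g_a$. Hence
$$r_\lambda(a)=\#\{\zeta\in Z\mid\zeta\ge g_a\}.$$
If $a$ is active then, by (\ref{core}), there is only one possibility for the first
bar which is added on the runners $\pm a$. This bar contributes $g_a$ to $Z$. The
hypothesis of (ii) says that no element of $Z$ lies in $[g_b,g_c)$, so (ii) follows.
\end{proof}

Now let $\bj=\bj_1\dots\bj_m$ be a word of content $w\delta$, written as a
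concatenation of thin words, which we call {\sf pieces}. An edge $a$ is
{\sf regular} if $3\le a\le\ell-2$ and each piece contains both or neither of $a-1$
and $a$. In this case let $A(a)$ be the set of $s$ such that $a-1$ occurs before $a$
in $\bj_s$.

Let $\sigma$ be a permutation with $\sigma\bj=\bj$. If $\sigma$ takes a letter of
$\bj_s$ to a place in $\bj_t$ then give that letter the {\sf label} $(s,t)$ and the
{\sf time} $m(s-1)+t$. Letters with the same time have the same label, so their
residues are distinct. A {\sf $\sigma$--word} is any word $\bv$ obtained by sorting
the letters of $\bj$ by increasing time.

Say that $\bv$ is {\sf direct} if, for each label $(s,t)$, the letters with that
label are ordered either as in $\bj_s$ or as in $\bj_t$. Then any two letters are in
the same order in $\bv$ as they are either before or after applying $\sigma$. So
$\sigma$ has a reduced expression for which
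\begin{equation}\label{factor}
\psi_\sigma e(\bj)\in R_{w\delta}\,e(\bv)\,R_{w\delta}.
\end{equation}

Suppose that a $\sigma$--word $\bv$ is the word of a tableau of shape
$\lambda/\kappa$. Let $X_k(i)$ be the time of the letter which corresponds to the
$k^{\text{th}}$ $i$--node, and put $S_r(i)=X_1(i)+\dots+X_r(i)$. A regular passive edge
$a$ is {\sf steady} if $X_k(a)=X_k(a-1)$ for all $k$. If $a$ is steady, of type $r$,
then the letters $a-1$ and $a$ carry the same $2w$ labels. By Lemma~\ref{edges}(i),
the times at which $a-1$ precedes $a$ in $\bv$ are then exactly
$X_1(a),\dots,X_r(a)$.

\begin{Lemma}\label{monotone}
Let $a$ be a regular passive edge and suppose that $0\le r\le2w$.
\begin{enumerate}
\item We have $S_r(a)\ge S_r(a-1)$.
\item Suppose that equality holds. If $r\le r_\lambda(a)$ then $X_k(a)=X_k(a-1)$ for
all $k\le r$. If $r\ge r_\lambda(a)$ then the same is true for all $k>r$. In
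particular, if $r=r_\lambda(a)$ then $a$ is steady.
\item Regular passive edges of type $0$ or $2w$ are steady. An interval of regular
passive edges contains at most $2wm^2$ unsteady edges of each other type.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{edges}(i) the difference $X_k(a)-X_k(a-1)$ is non--negative for
$k\le r_\lambda(a)$ and non--positive otherwise. As we run through the letters equal
to $i$, both $s$ and $t$ run through the pieces which contain $i$. Since $a$ is
regular, the differences therefore add up to zero. Parts (i) and (ii) follow, as
does the first claim in (iii). Along an interval of regular passive edges $S_r$ is
weakly increasing, and it increases strictly at each unsteady edge of type $r$. As
$0\le S_r\le2wm^2$ we are done.
\end{proof}

\section{Contracting an edge}
In this section we fix $a$, with $3\le a\le\ell-2$, and a bar core
$\kappa=(\kappa^-)^+$. Write $R=R_{w\delta}$ and let $R^-$ be the corresponding
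algebra for $\ell-1$.

Let $\bu$ be a word for $R^-$ and let $\eps$ be a choice of sign for each letter
$a-1$ in $\bu$. Define a word $\bu^\eps$ for $R$ as follows. First add $1$ to each
letter which is at least $a$. Then replace each letter $a-1$ with the {\sf pair}
$(a-1,a)$ if its sign is $+$, and with the pair $(a,a-1)$ if its sign is $-$. Let
$|\eps|$ be the number of minus signs, and write $\bu^+$ when there are none.

\begin{Lemma}\label{iota}
There is a linear map $\iota$ between the two Fock spaces such that
$\iota(\nu)=\pm\nu^+$ for all $\nu$ and
$\iota(f_\bu\kappa^-)=\sum_\eps(-1)^{|\eps|}f_{\bu^\eps}\kappa$ for all $\bu$.
\end{Lemma}

\begin{proof}
The map $\nu\mapsto\nu^+$ turns $f_i$ into $f_i$ if $i<a-1$, and into $f_{i+1}$ if
$i\ge a$. A move of residue $a-1$ commutes with a move of residue $a$ unless they are
the moves into and out of the same position $x=|a+\rho h|$. Together these two moves
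carry a bead from $x-1$ to $x+1$. They can be made in only one order, and residue
$a-1$ comes first if and only if $\rho\ge q_a$. Hence
$(f_af_{a-1}-f_{a-1}f_a)\nu^+=\sum\pm\mu^+$. Here $\mu$ is obtained by adding an
$(a-1)$--node to $\nu$, and the sign is negative when that node has level less than
$q_a$. Let $N(\nu)$ be the number of $(a-1)$--nodes of $\nu$ of level less than $q_a$,
and put $\iota(\nu)=(-1)^{N(\nu)-N(\kappa^-)}\nu^+$.
\end{proof}

We now lift this to modules. For an $R$--module $L$ let $C_\bu(L)$ be the complex with
$\bigoplus_{|\eps|=d}e(\bu^\eps)L$ in degree $d$. Its differential is the sum, with the
usual Koszul signs, of the generators $\psi_r$ which turn a positive pair into a
negative pair.

To each generator of $R^-$ we attach a chain map between these complexes. The map is
given by a matrix over $R$ which does not depend on $L$. A generator which involves
no letter $a-1$ acts as the same generator on each summand. A generator $y$ on a
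letter $a-1$ acts as $y$ on the letter $a-1$ of the corresponding pair. A crossing of
$a-1$ with a different letter acts as the product of two $\psi$'s which takes that
letter past the pair. These are chain maps, the last because the braid relation is
exact on three distinct letters.

It remains to cross two letters $a-1$. Number the four strands $1,2,3,4$ and put
$\tau=\psi_2\psi_1\psi_3\psi_2$. The relevant square has differentials
$$x\mapsto(\psi_1x,\psi_3x)\qquad\text{and}\qquad(x',x'')\mapsto\psi_3x'-\psi_1x'',$$
where $x$, $x'$ and $x''$ have signs $++$, $-+$ and $+-$. In degrees $0$, $1$ and $2$
we use the maps
\begin{equation}\label{chain}
\tau,\qquad(x',x'')\mapsto(\tau x''+\psi_2x',\ \tau x'+\psi_2x''),\qquad-\tau.
\end{equation}
The error in the braid relation is $1$ on $(a-1,a,a-1)$ and $-1$ on $(a,a-1,a)$.
Applying this relation twice in each case gives
\begin{align*}
\psi_1\tau x&=\tau\psi_3x+\psi_2\psi_1x,&
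\psi_3\tau x&=\tau\psi_1x+\psi_2\psi_3x,\\
\psi_1\tau x'&=\tau\psi_3x'+\psi_3\psi_2x',&
\psi_3\tau x''&=\tau\psi_1x''+\psi_1\psi_2x''.
\end{align*}
These four identities say that (\ref{chain}) is a chain map.

\begin{Lemma}\label{cohomology}
These chain maps make $H^d(L)=\bigoplus_\bu H^d(C_\bu(L))$ into an $R^-$--module.
\end{Lemma}

\begin{proof}
Let $\J$ be the ideal of $R$ generated by the $e(\bi)$ such that some initial segment
of $\bi$ has more letters $a$ than letters $a-1$. Put $e=\sum_\bu e(\bu^+)$. The degree
zero parts of our chain maps define an algebra homomorphism $R^-\to e(R/\J)e$. Indeed,
the relations which involve only the residues $a-2,\dots,a+1$ of $R$ lie in an ordinary
quiver Hecke algebra of type $A$. For these the claim is the subdivision theorem
\cite{Mak,RW}. Our signs are the correct ones because, modulo $\J$, the two $y$'s on a
positive pair are equal and $\tau y_3-y_1\tau=\psi_2\psi_3\psi_2=1$ on two positive
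pairs. Every other relation either involves no pair, or only slides across the pairs a
strand whose residue is not adjacent to $a-1$ or $a$. Such relations hold in $R$.

Thus $\Delta=(R/\J)e$ is an $(R,R^-)$--bimodule, and $\Ext^d_R(\Delta,L)$ is an
$R^-$--module. We compute it from a projective resolution. In
$R'=R_{\alpha_{a-1}+\alpha_a}$ right multiplication by $\psi_1$ is an injection
$R'e(a,a-1)\to R'e(a-1,a)$, and the only word of its cokernel is $(a-1,a)$. Take the
tensor product of these two term complexes, one for each pair, with the algebras
$R_{\alpha_i}$ for the other letters, and induce to $R$. By the basis theorem induction
is exact. So we obtain a projective resolution $K_\bu=\bigoplus_\eps Re(\bu^\eps)$ of a
quotient $\Delta_\bu$ of $Re(\bu^+)$.

Every word of $\Delta_\bu$ is a shuffle in which each letter $a$ follows its partner.
Hence $\J\Delta_\bu=0$. On the other hand, $e(\bu^\eps)\in\J$ whenever $|\eps|>0$.
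Therefore $\Delta_\bu=\Delta e(\bu^+)$. Finally, $\Hom_R(K_\bu,L)=C_\bu(L)$, and the
matrices above lift the action of the generators of $R^-$ on $\Delta$ to these
resolutions.
\end{proof}

We can now give a criterion for removing the runners $\pm a$ from a column.

\begin{Proposition}\label{criterion}
Let $\bj=\bu^\eps$ and suppose that the following hold.
\begin{enumerate}
\item $f_{\bu^\eta}\kappa=0$ for all $\eta\ne\eps$.
\item If $\sigma\bj=\bj$ then either $\sigma$ takes every pair to a pair of the same
sign, or $\sigma$ has a reduced expression for which $\psi_\sigma e(\bj)\dot M=0$ for all
simple modules $M$ in the block $(\kappa,w)$.
\end{enumerate}
Then there is a bijection $M\mapsto M^-$, from the simple modules in the block
$(\kappa,w)$ with $e(\bj)\dot M\ne0$ to the simple modules in the block $(\kappa^-,w)$
with $e(\bu)\dot M^-\ne0$, such that $P_M=(P_{M^-})^+$.
\end{Proposition}

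\begin{proof}
Put $d=|\eps|$ and $L=\bigoplus_M\dot M$. By (i) and (\ref{expand}) the complex
$C_\bu(L)$ consists of $e(\bj)L$, in degree $d$. So $e(\bu)R^-e(\bu)$ acts on $e(\bj)L$
through the $(\eps,\eps)$--entries of our matrices. We claim that its image $E$ is the
whole image of $e(\bj)Re(\bj)$.

If $r$ and $r+1$ are the places of a pair then $\psi_r$ kills $e(\bj)L$, and hence so
does $y_r-y_{r+1}=\pm\psi_r^2$. Therefore $E$ contains all of the $y$'s. We show that $E$
contains $\psi_\sigma$ by induction on the length of $\sigma$. The choice of reduced
expression is then immaterial, so by (ii) we may assume that $\sigma$ takes pairs to
pairs of the same sign. Thus $\sigma$ is induced by a permutation $\sigma^-$ of the
letters of $\bu$. Multiply the matrices along a reduced expression for $\sigma^-$. In
the $(\eps,\eps)$--entry of the product, the term which always uses $\tau$ in
(\ref{chain}) is $\pm\psi_\sigma$. All other terms have fewer $\psi$'s. This proves the
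claim.

The non--zero spaces $e(\bj)\dot M$ are pairwise non--isomorphic simple
$e(\bj)Re(\bj)$--modules. By the claim the same is true over $e(\bu)R^-e(\bu)$. So if
$e(\bj)\dot M\ne0$ then $\bigoplus_nH^n(\dot M)$ has exactly one composition factor $D_M$
which has $\bu$ as a word. It lies in degree $d$ and it determines $M$. If
$e(\bj)\dot M=0$ then there is no such factor.

Let $N$ run over the simple modules in the block $(\kappa^-,w)$. By Lemmas~\ref{thin}
and~\ref{iota} we can write $\iota(P_N)=\sum_Mc_{MN}P_M$. For any word $\bu'$, expand both
sides of Lemma~\ref{iota} using (\ref{expand}) and compare the coefficients of $P_M$. This
gives
$$\sum_Nc_{MN}\ch\dot N(\bu')=\sum_\eta(-1)^{|\eta|}\ch\dot M\big((\bu')^\eta\big)
  =\sum_n(-1)^n\ch H^n(\dot M)(\bu').$$
By (A), each $D_M$ is equal to $\dot N$ for some $N=M^-$, and $\iota(P_{M^-})=(-1)^dP_M$.
Since $\iota(\nu)=\pm\nu^+$, it follows from (\ref{positive}) that $P_M=(P_{M^-})^+$.
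Lastly,
$$\iota(f_\bu\kappa^-)=(-1)^df_\bj\kappa=\sum_M\ch\dot M(\bj)\,\iota(P_{M^-}).$$
As $\iota$ is injective, (\ref{expand}) shows that every $N$ with $e(\bu)\dot N\ne0$ has
the form $M^-$.
\end{proof}

The simplest case is when all of the signs are positive.

\begin{proof}[Proof of Theorem~\ref{remote}]
Let $\bu$ be a word of $\dot M^-$ and put $\bj=\bu^+$. We check the two conditions of
Proposition~\ref{criterion}.

Consider a tableau which starts at $\kappa$ and has word $\bu^\eta$. Suppose that just
before some pair it has reached a partition $\nu^+$. Then $|\nu|\le|q_a|$. Runner $a$ is
empty, and no bead is next to an empty position of runner $-a$. So no move of residue
$a$ is possible and the pair is positive. Its first move either fills a position on
runner $a$ or vacates a position on runner $-a$. The only possible move of residue $a$
then restores that position, so we again reach a partition in the image of $+$.

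By induction $\eta$ has no minus signs, which is condition (i). Moreover, the edge $a$ is
passive and of type $2w$ for the final partition $\lambda$.

For (ii), take the pieces of $\bj$ to be its pairs and its remaining single letters, so
that $a$ is regular. Let $\bv$ be a direct $\sigma$--word and choose $\psi_\sigma$ as in
(\ref{factor}). If $\psi_\sigma e(\bj)\dot M\ne0$ then $\bj$ and $\bv$ are words of $\dot M$.
By Corollary~\ref{oneshape} they are words of the same shape $\lambda/\kappa$. As $a$ is
passive of type $2w$ it is steady, by Lemma~\ref{monotone}(iii). So $\sigma$ takes pairs
to pairs.
\end{proof}

\section{The main theorem}
A general block need not have any runners to which Theorem~\ref{remote} applies. We now
show that each individual column has an edge which satisfies
Proposition~\ref{criterion}, provided that $\ell$ is large.

\begin{proof}[Proof of Theorem~\ref{removal}]
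By Lemma~\ref{thin}, $\dot M$ has a word $\bj$ with $m=4w$ pieces. Put
$$K=2wm^2=32w^3\qquad\text{and}\qquad K'=26w^2K=832w^5.$$
At most $2m+4\le12w$ edges are not regular.

\smallskip\noindent{\it Step 1: most edges are passive for all relevant partitions.}
Say that $\lambda\in\B(\kappa,w)$ is {\sf close} if $r_\lambda(b)=|A(b)|$ for all but at most
$K'$ regular edges $b$. Suppose that we reorder the letters inside the pieces of $\bj$,
changing $A(b)$ for at most one regular edge $b$. The result is a $\sigma$--word for
$\sigma=1$. We claim that if it is the word of a tableau of shape $\lambda/\kappa$ then
$\lambda$ is close.

Indeed, the regular passive edges form at most $13w$ intervals. By
Lemma~\ref{monotone}(iii) at most $13w(2w-1)K$ of these edges are unsteady. At a steady
edge whose set $A(b)$ was not changed we have $r_\lambda(b)=|A(b)|$. The claim follows
because $13w(2w-1)K+w+1\le K'$.

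For each $r$, list the regular edges $b$ with $|A(b)|=r$ in order of increasing $g_b$.
Call the first $K'+1$ and the last $K'+1$ of them {\sf extreme}. By
Lemma~\ref{edges}(ii), a regular edge $b$ which is not extreme is passive, of type
$|A(b)|$, for every close $\lambda$.

\smallskip\noindent{\it Step 2: the choice of $a$.}
Fix one tableau which starts at $\kappa$ and has word $\bj$. Discard the edges which are
not regular, the extreme edges, and the edges which are unsteady for this tableau. The
number of discarded edges is at most
$$12w+(2w+1)(2K'+2)+K'\le6000w^6.$$
The other edges form at most $6000w^6$ intervals. Now $(2w+1)(2K+2)\le198w^4$ and
$\ell>6000w^6(1+198w^4)$. So one of these intervals, $J$ say, contains $2K+3$ edges of the
same type $r$.

For our fixed tableau the times $X_k(i)$ are constant along $J$. Therefore these $2K+3$
edges all have the same set $A(b)=A$, and $|A|=r$. Let $a$ be the middle one and call the
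others {\sf guards}. There are $K+1$ guards on each side of $a$. Hence, by
Lemma~\ref{monotone}(iii):
\begin{itemize}
\item[$(*)$] for any tableau of shape $\lambda/\kappa$, where $\lambda$ is close, whose word
is a $\sigma$--word, there are steady guards $b<a<c$.
\end{itemize}

By interchanging neighbouring letters which differ by at least two, we can make $a-1$ and
$a$ adjacent in every piece which contains them. This does not change the sets $A(b)$, and
$\bj$ remains a word of $\dot M$. So we may assume that $\bj=\bu^\eps$, where the positive
pairs lie in the pieces indexed by $A$. It remains to check the conditions of
Proposition~\ref{criterion}. Let $T=\{m(s-1)+s\mid s\in A\}$.

\smallskip\noindent{\it Step 3: condition} (i).
Suppose that $\bu^\eta$ is the word of a tableau of shape $\lambda/\kappa$. It is a
$\sigma$--word for $\sigma=1$, and $\lambda$ is close by Step~1. At the guards $b$ and $c$
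given by $(*)$ we have $\{X_1,\dots,X_r\}=T$. By Lemma~\ref{monotone}(i), $S_r$ is therefore
constant from $b$ to $c$.

Since $\sigma=1$, the set of all $2w$ times is constant along $J$. So
Lemma~\ref{monotone}(ii) shows that the set $\{X_1,\dots,X_r\}$ is constant from $b$ to $c$,
and that $a$ is steady. Thus the positive pairs of $\bu^\eta$ are those whose times lie in
$T$; that is, $\eta=\eps$.

\smallskip\noindent{\it Step 4: condition} (ii).
Suppose that $\sigma\bj=\bj$. Let $\bv$ be the direct $\sigma$--word in which the letters with
label $(s,t)$ are ordered as in $\bj_s$ if $s\in A$, and as in $\bj_t$ otherwise. Choose
$\psi_\sigma$ as in (\ref{factor}). Suppose that $\psi_\sigma e(\bj)\dot N\ne0$ for some simple
module $N$ in the block. By Corollary~\ref{oneshape}, $\bj$ and $\bv$ are words of the same
shape $\lambda/\kappa$. In particular, $\lambda$ is close. Take a tableau of this shape with
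word $\bv$.

Let $b$ be a steady edge which is either $a$ or a guard. The labels $(s,t)$ of the letters
$b-1$ and $b$ form the graph of a single permutation of $2w$ pieces. By the definition of
$\bv$, the letter $b-1$ precedes $b$ at the label $(s,t)$ if and only if $s\in A$ or $t\in A$.
This happens for exactly $r_\lambda(b)=|A|$ labels. Therefore
\begin{equation}\label{signs}
s\in A\iff t\in A,\qquad\text{and}\qquad S_r(b)=\sum_{x\in T}x.
\end{equation}
Applying this to the two guards in $(*)$ shows that $S_r$ is constant between them. So $a$ is
steady, by Lemma~\ref{monotone}(ii), and $\sigma$ takes pairs to pairs. By (\ref{signs}) it
preserves their signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bounded}]
Apply Theorem~\ref{removal} repeatedly over a field of characteristic $p$. Each column then has
the same non--zero entries as a column for some $\ell\le\ell_0(w)$. For such $\ell$ the size of
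$\B(\kappa,w)$ is bounded in terms of $w$. Also, by (\ref{expand}) and (\ref{positive}),
$d_{\lambda M}$ is at most the number of tableaux of shape $\lambda/\kappa$, which is at most
$(wh)!$. Now use (\ref{convert}). A simple supermodule is a sum of at most two simple modules,
so there are similar bounds for modules. The Cartan invariants are scalar products of columns.
\end{proof}

For Theorem~\ref{main} we need one more observation, which deals with small $\ell$.

\begin{Lemma}\label{base}
There is an absolute constant $C'$ with the following property. If $\beta$ is a sum of $n\ge2$
simple roots and $p>\exp(\exp(C'n\log n))$ then every simple $R_\beta$--module over $\Q$ remains
simple modulo $p$.
\end{Lemma}

\begin{proof}
Over $\Z$ the module $Y=R_\beta/\sum_rR_\beta y_r$ is free of rank at most $(n!)^2$. Over any
field, every simple module is a quotient of $Y$. So, by (A), the form
$(x,x')\mapsto\operatorname{tr}_Y(xx')$ on $R_\beta$ has rank at most $\sum_D(\dim D)^2$, summed
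over the simple modules. Equality holds over $\Q$.

Suppose that the rank does not drop modulo $p$. Then $\sum_D(\dim D)^2$ is at least as large in
characteristic $p$ as it is over $\Q$. Every simple module in characteristic $p$ occurs in the
reduction of a simple module over $\Q$, so this forces all of these reductions to be simple.

It is therefore enough to bound one non--zero minor of maximal size. This size is at most
$(n!)^4$. In the usual grading the $\psi$'s have bounded degree and the $y$'s have positive
degree. So the basis elements which act non--trivially on $Y$ are monomials of length $O(n^2)$.
Rewriting a monomial of length $O(n^2)$ in terms of the basis takes $O(n^2)$ rounds, each of
which lowers the number of $\psi$'s in the remaining terms. In each round a term gives rise to
at most $n^{O(n^2)}$ new terms. Hence the traces are at most $\exp(n^{O(1)})$ in absolute value,
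and Hadamard's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We must show that each block of weight $w$ has the same columns in characteristics $0$ and $p$.
By (\ref{expand}) and Lemma~\ref{thin}, this holds if and only if the characters $\ch\dot M$ are
the same. We argue by induction on $\ell$, keeping $p$ fixed.

If $\ell\le\ell_0(w)$ then $w\delta$ is a sum of $O(w^{11})$ simple roots. For a suitable $C$,
Lemma~\ref{base} shows that each $\dot M$ over $\Q$ remains simple modulo $p$. By
Lemma~\ref{truncate} and (A), the reductions are exactly the modules $\dot M$ in characteristic
$p$.

Now suppose that $\ell>\ell_0(w)$, and let $M$ be a simple module in characteristic $p$. The
proof of Theorem~\ref{removal} gives $a$ and a word $\bj=\bu^\eps$ of $\dot M$. Once $\bj$ has
been chosen, that proof verifies the conditions of Proposition~\ref{criterion} over every
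field. In characteristic $p$ we have $P_M=(P_{M^-})^+$, where $\bu$ is a word of $\dot M^-$. By
induction there is a simple module over $\Q$ with the same character and the same column as
$M^-$. So Proposition~\ref{criterion}, applied over $\Q$, shows that $P_M$ is a column in
characteristic zero. Both sets of columns are bases of $V(\kappa,w)$, so they are equal. The
last statement of the Theorem follows from (\ref{convert}) with $h=p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{primes}]
We may assume that $p_0(w)\ge7$. By Theorem~\ref{main} the columns for $h=p$ are the same in
characteristics $p$, $0$ and $p'$. Now apply Theorem~\ref{remote} $(p'-p)/2$ times in
characteristic $p'$. If $q_a$ is always chosen to be even then the powers of two in
(\ref{convert}) do not change.
\end{proof}

We have made no effort to optimize $\ell_0(w)$ or $p_0(w)$. However, no polynomial can replace
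$p_0(w)$.

\begin{Proposition}
There is a constant $c>1$ such that, for all large $t$, there exist a prime $p>c^t$ and a spin
$p$--block of weight at most $t^3$ for which the conclusion of Theorem~\ref{main} fails.
\end{Proposition}

\begin{proof}
By \cite{W2} and its appendix, some prime $p>c^t$ occurs as torsion in the local integral
intersection cohomology of a Schubert variety for $GL_t$. These singularities occur among the
representations of a quiver of type $A_{2t-1}$ with dimension vector
$\beta=\alpha_1+2\alpha_2+\dots+t\alpha_t+\dots+\alpha_{2t-1}$. As explained in \cite{W1}, some
simple module $D$ over $\Q$ for the corresponding quiver Hecke algebra is therefore reducible
modulo $p$. Take $h=p$. For large $t$ we have $\ell\ge2t$, so this algebra is our $R_\beta$.

Let $\kappa$ be the bar core with $q_a=t\max(2t-a,0)$. Under the copy of $\mathfrak{sl}_{2t}$ for
the vertices $1,\dots,2t-1$ it generates the irreducible module whose highest weight takes the
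value $t$ on each simple coroot. The coefficients of $\beta$ are at most $t$. So the only linear
relations between the vectors $f_\bj\kappa$, for $\bj$ of content $\beta$, come from the Serre
relations. The character of $D$ satisfies these relations, so $D=\dot M$ for some $M$ by
Lemma~\ref{truncate} and (A). By the same Lemma in characteristic $p$, the module $M$ is
reducible modulo $p$.

Normalize the invariant form so that $(\alpha_1,\alpha_1)=4$. Then $(\Lambda_0,\delta)=2$. As
$\beta$ is a sum of $t^2$ simple roots, the weight $w$ of the block of $M$ satisfies
$4w=2(\Lambda_0-\theta,\beta)-(\beta,\beta)\le4t^3$.
\end{proof}

\section{Examples}
We first return to the columns in the introduction. Take $h=p\ge11$, $\kappa=\varnothing$ and
$w=2$, and let $\bj$ be the word $(0,1,\dots,\ell,\dots,1,0)$ written twice. Following the beads
shows that
$$f_\bj\varnothing=(2p)+(2p-1,1)+2\,(p+1,p-1)+2\,(p,p-1,1).$$
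Let $X_M$ be the basic spin module. By \cite{Wa} it is the only composition factor of
$\bar S(2p)$, where it occurs twice, and it occurs once in $\bar S(2p-1,1)$. Hence
$\ch M(\bj)=2$, and $f_\bj\varnothing-2P_M$ involves only the last two partitions. This vector
comes from a projective character, which vanishes on the $p$--singular classes. By Morris's
recursion~\cite{Mo} it must be zero. So $P_M=\frac12f_\bj\varnothing$, and (\ref{convert}) gives
the entries $2,1,2,2$. The word $\bj$ has two positive and two negative pairs at each edge $a$
with $3\le a\le\ell-2$. So the cohomology in Lemma~\ref{cohomology} which sees this word lies in
degree two.

In the theorem of James and Mathas an empty runner may be inserted anywhere. This is not true
for spin blocks. For $h=p$, $\kappa=\varnothing$ and $w=1$ the columns are \cite{Mu}
$$(p-k+1,k-1)+(p-k,k),\qquad\text{for }1\le k\le\ell.$$
Take $p=11$ and $k=3$, so that the column is $(9,2)+(8,3)$. Inserting empty runners with $a=4$
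gives $(11,2)+(10,3)$, which is a column for $p=13$. Inserting them with $a=3$ gives
$(11,2)+(9,4)$, which is not. This is why the runners in Theorem~\ref{removal} are chosen to suit
the column, and why Theorem~\ref{remote} places a condition on $q_a$.

\end{document}
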